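\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\title{Embedding spanning trees in subgraphs of pseudo-random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\eps}{\epsilon}
\newcommand{\one}{{\bf 1}}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $G$ is an $(n,d,\lambda)$-graph with $\lambda\le\eps(\gamma,\Delta)d$, then every spanning subgraph of $G$ of minimum degree at least $(1/2+\gamma)d$ contains all trees on $n$ vertices of maximum degree at most $\Delta$. The constant $1/2$ is best possible, and $d$ may be a constant. More generally, in a graph without dense spots any fixed spectral gap forces all spanning trees of bounded degree.
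\end{abstract}

\section{Introduction}

We look for conditions under which a sparse graph contains all spanning trees of bounded degree. Call a graph on $n$ vertices {\em $\Delta$-universal} if it contains every tree on $n$ vertices of maximum degree at most $\Delta$.

Krivelevich \cite{Kri} showed that a given spanning tree of maximum degree $\Delta$ appears in $G(n,p)$ with high probability ({\bf whp}) once $np\ge C(\eps)\Delta\ln n+n^{\eps}$, and asked for conditions that apply to pseudo-random graphs. Montgomery \cite{Mon} proved that $G(n,C\ln n/n)$ is {\bf whp} $\Delta$-universal, and by \cite{CLZ} the constant $C$ need not depend on $\Delta$.

An {\em $(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues are at most $\lambda$ in absolute value. Alon, Krivelevich and Sudakov \cite{AKS} asked whether such a graph is $\Delta$-universal when $d/\lambda$ exceeds a constant depending on $\Delta$. Progress was made in \cite{JKS,HY,HMMP}, and the case of paths was settled in \cite{DMMPS}. Very recently Chen and Zhang \cite{CZ} answered the question, showing that $d/\lambda\ge C\Delta^4$ is enough.

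These theorems require the whole host graph to look random. For dense graphs much less is needed: by the theorem of Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KSS}, minimum degree $(1/2+\gamma)n$ implies $\Delta$-universality for large $n$. The sparse counterpart is a question of {\em local resilience} \cite{SV}: does a pseudo-random graph stay universal when almost half of the edges at each vertex are deleted? In random graphs this was proved for almost spanning trees in \cite{BCS}, and for spanning trees and polynomially large degrees in \cite{ABET}. For $(n,d,\lambda)$-graphs with a constant ratio $d/\lambda$, the corresponding statement for Hamilton cycles was obtained by Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov \cite{DKL}. We prove it for all trees of bounded degree. Below, $J$ denotes an all-ones matrix and $\|\cdot\|$ the operator norm.

\begin{theorem}\label{th1}
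For every $\Delta\ge2$ and $\gamma>0$ there is $\eps>0$ with the following property. Let $d>0$, and let $G$ be a graph on $n$ vertices with all degrees in $(1\pm\eps)d$ and with $\|A_G-\frac dnJ\|\le\eps d$. Then every spanning subgraph of $G$ of minimum degree at least $(1/2+\gamma)d$ is $\Delta$-universal.
\end{theorem}

The theorem applies to $(n,d,\lambda)$-graphs with $\lambda\le\eps d$. It applies {\bf whp} to random regular graphs of large constant degree \cite{Fri}, and to $G(n,p)$ with $p\ge C\ln n/n$ \cite{LR}. Up to the values of the constants, it therefore contains the theorems of \cite{KSS}, \cite{Mon} and \cite{CZ}. The constant $1/2$ is optimal, since $G$ has a disconnected spanning subgraph of minimum degree $(1/2-o_d(1))d$.

The subgraphs in Theorem \ref{th1} may be tripartite, or consist of two halves with few edges between them, so they need not be good spectral expanders. What they keep is some spectral gap and the absence of dense spots. Our main result says that this is enough. Write $P(X,Y)=\sum_{x\in X,y\in Y}P(x,y)$.

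\begin{theorem}\label{th2}
For every $\Delta\ge2$, $0<\gamma<1$ and $K\ge1$ there is $\eps>0$ with the following property. Let $G$ be a graph on $n\ge1/\eps$ vertices, and let $P$ be a symmetric stochastic matrix supported on the edges of $G$. Suppose that $\|P-J/n\|\le1-\gamma$ and that
\begin{equation}\label{sparse}
P(X,Y)\le K\frac{|X||Y|}{n}+\eps\sqrt{|X||Y|}\qquad\mbox{for all }X,Y\subseteq V(G).
\end{equation}
Then $G$ is $\Delta$-universal.
\end{theorem}

For a $d$-regular graph take $P=A_G/d$. Then under (\ref{sparse}) the requirement $d/\lambda\ge C(\Delta)$ can be replaced by, say, $d/\lambda\ge1.01$, whatever $\Delta$ is. A condition of a similar kind is used for Hamilton cycles in \cite{DKL}. For trees it cannot be omitted, however large $d$ is. To see this, replace each vertex of a large cubic graph with $\lambda\le2.9$ by $s$ twins. The new graph has degree $3s$ and $d/\lambda\ge3/2.9$. Its radius is at least $\log_2(n/s)-2$, while some tree on $n$ vertices of maximum degree four has radius at most $\log_3n+1$.

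Theorem \ref{th2} rests on the following blow-up lemma for forests. It is essential that $\eps$ does not depend on the number of classes.

\begin{theorem}\label{th3}
For every $\Delta\ge2$ there is $\eps>0$ with the following property. Let $R$ be a graph on $[t]$ of maximum degree at most $\Delta$, let $N\ge t/\eps$, and let $V_1,\ldots,V_t$ be disjoint vertex sets in a graph $G$, each of size $N-1$ or $N$. Suppose that for every edge $ab$ of $R$ there is a nonnegative $V_a\times V_b$ matrix $P_{ab}$, supported on the edges of $G$, with all row and column sums in $1\pm\eps$ and with $\|P_{ab}-J/N\|\le\eps$. Let $T$ be a forest of maximum degree at most $\Delta$, and let $c:T\to R$ be a homomorphism with $|c^{-1}(a)|=|V_a|$ for all $a$. Then $T$ has an embedding in $G$ that maps each $c^{-1}(a)$ onto $V_a$.
\end{theorem}

Here is an outline of the argument. To prove Theorem \ref{th3} we pass to a regular subgraph of large girth (Lemma \ref{le3}), expand the number of embeddings around its mean value, and bound the terms of the expansion in two ways (Lemmas \ref{le4} and \ref{le5}). This part follows the method of Chen and Zhang \cite{CZ}, who build on an expansion of Han and Zhan \cite{HZ} and on an idea from \cite{BFK}. The integral formula, the layers, the adaptive choice of radii, the cuts on the universal cover and the exposure argument all come from \cite{CZ}. Their statements concern a single class, so we give full proofs. We allow arbitrarily many classes and forbidden vertices, and we shorten the estimates by dividing the edges into just two kinds.

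To deduce Theorem \ref{th2} we must arrange {\em all} vertices of $G$ in an odd cycle of equal classes, with consecutive classes forming excellent expanders (Lemma \ref{le7}). The regularity lemma does this for most vertices. At constant degree the others cannot simply be inserted, as there may be balls of radius of order $\log n$ consisting of exceptional vertices only. We deal with this by moving a small random set of vertices to foreign classes. These vertices are distributed according to the successive steps of a random walk started in a cluster, each generation being supported by the previous one. The spectral gap makes the last generation present everywhere, and it can then support any vertex in any class.

We omit rounding signs where they do not matter. The quantity $e(X,Y)$ counts ordered pairs. Section 2 contains the proofs, and Section 3 some remarks and open problems.

\section{Proofs}

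We use the Chernoff--Hoeffding bounds, the Local Lemma \cite{AS} and the max-flow min-cut theorem freely. Two further tools concern matrices.

\begin{lemma}\label{le1}
Let $P$ be a symmetric nonnegative matrix with zero diagonal, row sums at most $2$ and entries at most $1/D$. There is a graph $\Gamma$, contained in the support of $P$, such that $\|A_\Gamma-DP\|\le24\sqrt D$ and every degree is within $12\sqrt D$ of $D$ times the corresponding row sum.
\end{lemma}

\Proof Kyng, Luh and Song \cite{KLS} proved that for independent, finitely supported scalar random variables $\xi_e$ and vectors $u_e$, some outcome satisfies
$$
\Big\|\sum_e(\xi_e-{\mathbb E}\xi_e)u_eu_e^T\Big\|\le4\Big\|\sum_e{\rm Var}(\xi_e)(u_eu_e^T)^2\Big\|^{1/2}.
$$
For each pair $xy$ let $\xi_{xy}$ be an indicator with mean $DP(x,y)$, and let $u_{xy}=\one_{\{x,y\}}$. The right side is at most $4\sqrt{8D}\le12\sqrt D$. The matrix on the left is $A_\Gamma-DP$ plus the diagonal matrix of the degree errors. Both claims follow. \eop

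The next statement is Lemma 3.3 of Bilu and Linial \cite{BL}, applied to the symmetric matrix with off-diagonal blocks $M$ and $M^T$.

\begin{lemma}\label{le2}
Let $M$ be a real matrix with absolute row and column sums at most $d$. If $\alpha\le d$ and $|M(X,Y)|\le\alpha\sqrt{|X||Y|}$ for all $X,Y$, then $\|M\|=O(\alpha\ln(2d/\alpha))$.
\end{lemma}

\subsection{The blow-up lemma}

In this subsection $C$ and the implicit constants depend on $\Delta$ only. We fix an integer $D$ that is large in terms of $\Delta$, put $\delta=D^{-1/30}$, and take $\eps$ small in terms of $D$.

In the setting of Theorem \ref{th3}, add a new vertex to every class of size $N-1$. Join it to all vertices of the adjacent classes, and set the new matrix entries equal to $1/N$. The hypotheses still hold with $2\eps$ in place of $\eps$, and all classes now have size $N$. Call the new vertices {\em forbidden}. There is at most one in each class.

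\begin{lemma}\label{le3}
There is a subgraph $H$ on $\bigcup V_a$ of girth greater than $\ln N/(2\ln D)$, with edges only between classes adjacent in $R$, such that for every $ab\in E(R)$ the graph $H[V_a,V_b]$ is $D$-regular and the matrix $W_{ab}=A_H[V_a,V_b]/D-J/N$ has norm at most $\delta$.
\end{lemma}

\Proof Put $M=D^3$ and apply Lemma \ref{le1} to each pair. We get a graph $\Gamma$ in which each pair has degrees $M+O(\sqrt M)$ and a biadjacency matrix within $O(\sqrt M)$ of $MJ/N$ in norm. Let $\Pi$ be the block matrix with a block $J/N$ for each pair of adjacent classes. Then $A_\Gamma=M\Pi+E$ with $\|E\|=O(\sqrt M)$. The identity $A_\Gamma^s-E^s=\sum_{i<s}A_\Gamma^i(M\Pi)E^{s-1-i}$ shows that a vertex lies in at most $(CM)^s/N+(C\sqrt M)^s$ cycles of length $s$.

Put $D_1=D+21D^{0.6}$, and keep each edge of $\Gamma$ independently with probability $D_1/M$. Consider the following bad events. The edges determining each event $A$ are covered by a set of $s(A)$ vertices.
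\begin{itemize}
\item A given vertex has degree outside $D_1\pm D^{0.6}$ in a given pair. Here $s=1$, and the probability is at most $2e^{-D^{0.2}/4}$.
\item A given cycle of length $s\le\ln N/(2\ln D)$ is kept. For each $s$, the probabilities of these events at one vertex sum to at most $(CD^{-1/2})^s$.
\item A given set of $s\le D^{-0.2}N$ vertices, connected in a pair of $\Gamma$, spans more than $D^{0.85}s$ kept edges. The mean is at most $2D^{0.8}s$, so the probability is at most $e^{-D^{0.85}s}$. A vertex lies in at most $(CM)^s$ such sets.
\item In a given pair, some $X,Y$ have $|e(X,Y)-D_1|X||Y|/N|>D^{0.6}N$. Here $s=N$, and the probability is at most $4^Ne^{-\Omega(D^{0.2}N)}$.
\end{itemize}
Let $x_A=e^{s(A)}\Pr(A)$. For every vertex $v$, the sum of $x_A$ over the events involving an edge at $v$ is at most $1/2$. So the product of $1-x_{A'}$ over the events $A'$ sharing an edge with $A$ is at least $e^{-s(A)}$. By the Local Lemma some outcome avoids all bad events. It has the required girth.

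Consider a pair of classes in this outcome, and sets $X,Y$ on opposite sides with $|X|\le|Y|$. We claim that
$$
\big|e(X,Y)-D_1|X||Y|/N\big|\le2D^{0.95}\sqrt{|X||Y|}.
$$
If $|X|\le D^{-0.1}|Y|$, this follows from the degree bound. Otherwise it follows from the third kind of event if $|Y|\le D^{-0.2}N/2$, and from the fourth if not. By Lemma \ref{le2}, the biadjacency matrix is within $D^{0.96}$ of $D_1J/N$.

The pair has a $D$-factor provided $e(X,Y)\ge D(|X|-|\bar Y|)$ for all $X,Y$, where $\bar Y$ is the complement of $Y$ in its class. By symmetry assume $|X|\le|Y|$. We may also assume $|\bar Y|<|X|$, so that $|\bar Y|<N/2$. If $|\bar Y|\le\frac{10}{11}|X|$, use
$$
e(X,Y)\ge(D+20D^{0.6})|X|-(D+22D^{0.6})|\bar Y|.
$$
Otherwise use $e(X,Y)\ge D|X|-(D_1/2+D^{0.96})|X|\ge D|X|/3$. Passing to the $D$-factor deletes at most $22D^{0.6}$ edges at each vertex, so $\|W_{ab}\|\le2D^{-0.04}\le\delta$. \eop

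Fix this graph $H$. We write $W(y,y')$ for the entries of the matrices $W_{ab}$. These matrices have zero row and column sums, and absolute row and column sums at most $2$.

A {\em layered tree} is a rooted tree $Q$, with root $o$ and $m\ge1$ edges, together with a homomorphism $c:Q\to R$, an integer {\em layer} $i(e)$ for each edge, and an integer interval $I_u$ for each vertex. We require that the layers of the edges at $u$ form an interval, that $I_u$ is either this interval or its extension by one integer to the left, and that at most $\Delta$ edges at $u$ lie in any one layer. Thus $|I_u|\le\deg(u)+1$ and $\sum_u|I_u|\le4m$.

The {\em indices} of $u$ are the pairs $(i,c(u))$ with $i\in I_u$. Let $m_j$ be the number of vertices having index $j$, so that $\sum_jm_j\le4m$. An edge $e$ with upper end $u$ has index $j(e)=(i(e),c(u))$. Its {\em height} $r(e)$ is the length of a longest downward path starting with $e$. Call $e$ {\em high} if $m_{j(e)}\ge N\delta^{r(e)/2}$, and {\em low} otherwise. Let $h$ be the number of high edges.

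A labelling assigns to each vertex $u$ a label $y_u\in V_{c(u)}$. It is {\em legal} if no label is forbidden and distinct vertices with a common index have distinct labels. Fix a non-forbidden label $y_o$ for the root, and put
$$
S(Q)=\sum_{y\ {\rm legal}}\ \prod_{uv\in E(Q)}W(y_u,y_v).
$$

\begin{lemma}\label{le4}
$|S(Q)|\le C^m\delta^{h/2}$.
\end{lemma}

\Proof At each vertex, number the child edges in each layer by $p(e)\in[\Delta]$. Introduce variables $z_{i,y}$ and $\xi_{i,r,p,y}$ for $y\in V(H)$, and write $\xi_{e,y}=\xi_{i(e),r(e),p(e),y}$. To a labelling associate the monomial
$$
\prod_u\ \prod_{i\in I_u}z_{i,y_u}\prod_{e\ \mbox{\scriptsize child edge of }u}\xi_{e,y_u}.
$$
It is squarefree exactly when vertices with a common index have distinct labels. Let $\Lambda$ be the linear functional that sends squarefree monomials to $1$ and all others to $0$. It acts on each variable as $f\mapsto f(0)+f'(0)$.

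In one variable we have $|f(0)+f'(0)|\le\max_{|x|=2}|f(x)|$, because
$$
f(0)+f'(0)=\frac1{2\pi}\int_0^{2\pi}f(2e^{\sqrt{-1}\phi})(1+\cos\phi)\,d\phi.
$$
On a circle of radius $\rho<2$, Cauchy's estimate gives the same bound with an extra factor $1+1/\rho\le e^{2/\rho^2}$, which we call the {\em cost}. So we may bound $|\Lambda f|$ by fixing the variables one at a time at suitable points of circles, where each radius may depend on the values already fixed.

The {\em type} of an edge $e$ consists of $j(e)$ and the isomorphism class of the subtree below $e$, with all its classes, layers, intervals and numbers $p$. It determines the height of $e$ and whether $e$ is high. Let $\kappa$ be a large constant depending on $\Delta$. For an edge of type $\theta$, whose lower end $u$ has child edges $e_1,\ldots,e_a$ of types $\theta_1,\ldots,\theta_a$, define
$$
g_\theta(y)=\kappa^{-a-1}\prod_{i\in I_u}z_{i,y}\prod_{b=1}^a\xi_{e_b,y}A_{\theta_b}(y),\qquad A_\theta=Wg_\theta/\tau_\theta .
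$$
Here $y\in V_{c(u)}$ is not forbidden, and $g_\theta=0$ elsewhere. The function $A_\theta$ lives on the class of the upper end, and $\tau_\theta$ is $\delta^{1/2}$ for high types and $1$ for low ones. Define $g_o$ at the root by the same formula. Expanding the recursion gives
\begin{equation}\label{rec}
S(Q)=\kappa^{2m+1}\delta^{h/2}\Lambda\big(g_o(y_o)\big).
\end{equation}

The following sums run over distinct types occurring in $Q$. Let $\Phi_{j,r}=\sum|g_\theta|^2$ over the types of index $j$ and height $r$. For $y\in V_b$, let $\Psi_{i,r}(y)=\sum|A_\theta(y)|^2$ over the types of index $(i,b)$ and height $r$. These functions involve only $\xi$-variables of height less than $r$. Fix all $z$-variables with radius $2$. Then, in increasing order of $r$, fix $\xi_{i,r,p,y}$ with radius
$$
\rho_{i,r}(y)=\min\big\{2,(2^r\Psi_{i,r}(y))^{-1/2}\big\}.
$$
Put $U_{i,r}=\rho_{i,r}^2\Psi_{i,r}\le\min\{4\Psi_{i,r},2^{-r}\}$. Then $\sum_rU_{i,r}\le1$ pointwise. In particular all factors $\xi_{e,y}A_\theta(y)$ have modulus at most one, and $|g_o(y_o)|\le1$.

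We show by induction on $r$ that for every index $j=(i,b)$,
\begin{equation}\label{ind}
\|\Phi_{j,r}\|_\infty\le\frac{2^{-r}}{16\Delta},\qquad\|\Phi_{j,r}\|_1\le N\delta^{r-1},\qquad\sum_{y\in V_b}\Psi_{i,r}(y)\le N\delta^r .
\end{equation}
The third bound follows from the second, since $\|W/\tau_\theta\|^2\le\delta$ on each pair of classes. For $r=1$ there are at most two types for each lower class, and $|g_\theta|\le4/\kappa$, so the first two bounds hold.

Consider a type of height $r+1$ with lower end $u$ in a given class and with $a\ge1$ child edges. As $i\in I_u$ and $|I_u|\le a+2$, there are at most $C^a$ choices for $I_u$, the layers of the child edges, and the position of one child edge of height $r$. These data and the types of the child edges determine the type. Sum over the child types independently. The distinguished child contributes at most $U_{i',r}(y)$, where $i'$ is its layer, and every other child contributes at most one. Hence
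$$
\Phi_{j,r+1}(y)\le\sum_{a\ge1}C^a\kappa^{-2a-2}\sum_{|i'-i|\le a+1}U_{i',r}(y).
$$
Also $\Phi_{j,r+1}$ is supported on at most $\Delta$ classes. For large $\kappa$ this gives (\ref{ind}) for $r+1$.

It remains to add up the costs. If the types of index $j=(i,b)$ and height $r$ are low, then Cauchy--Schwarz gives $\Psi_{i,r}\le4\Delta\|\Phi_{j,r}\|_\infty\le2^{-r}/4$ on $V_b$. So the radius is $2$ and there is no cost. If they are high, then the logarithm of the cost of the corresponding variables is at most
$$
\Delta2^{r+1}\sum_{y\in V_b}\Psi_{i,r}(y)\le\Delta2^{r+1}N\delta^r\le\Delta2^{r+1}\delta^{r/2}m_j.
$$
The sum over $j$ and $r$ is $O(m)$, and (\ref{rec}) completes the proof. \eop

\begin{lemma}\label{le5}
$|S(Q)|\le C^m\delta^{(m-h)/240}$.
\end{lemma}

\Proof \step{Step 1: cancellation.} Label $Q$ at random, from the root downwards. Each edge is independently a {\em step} or a {\em jump}, with probability $1/2$ each. The lower end $u$ of a step receives a uniformly random $H$-neighbor in $V_{c(u)}$ of the label of the upper end. The lower end $u$ of a jump receives a uniformly random vertex of $V_{c(u)}$. If $\sigma$ is $-1$ to the number of jumps, then $S(Q)=2^m{\mathbb E}[\sigma\one_{\rm legal}]$.

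Give each vertex of $Q$ its own copy of the universal cover of $H$. This is a forest in which a vertex has $D$ neighbors in each adjacent class, so its class-preserving automorphisms are transitive on every class. The {\em lift} of the root, or of the lower end of a jump, is a fixed preimage of its label in its own copy. Steps are lifted along the covering map. Let $\tilde P$ be the adjacency operator of the union of the copies, divided by $D$. Then $\|\tilde P\|\le2\sqrt{\Delta/D}\le\delta$.

Write $[u,v]$ for the path in $Q$ between $u$ and $v$. To each violation of legality we assign a subtree, its {\em obstruction}.
\begin{itemize}
\item If $u\ne v$ have a common index and equal lifts, it is $[u,v]$.
\item If they have a common index and equal labels but distinct lifts, it is $[o,u]\cup[o,v]$.
\item If $y_u$ is forbidden, it is $[o,u]$.
\end{itemize}
A set $X$ of edges is a {\em cut} if it meets every obstruction. The components of $Q-X$ are called {\em blocks}, and they form a rooted tree. For a block $B$, the {\em $B$-coordinate} of any vertex of $Q$ is its label if $B$ is the root block, and its lift otherwise. Then $X$ is a cut if and only if the root block has no forbidden label and, within each block $B$, vertices with a common index have distinct $B$-coordinates.

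Fix $X\ne\emptyset$, and take $s\in X$ with no edge of $X$ below it. The subtree below $s$ is a block. Condition on all random choices outside $s$ and this subtree, and on which edges of the subtree are jumps. By transitivity, the probability that this block satisfies its condition does not depend on the label of its top vertex. So it is the same whether $s$ is a step or a jump, and therefore ${\mathbb E}[\sigma\one_{X\ {\rm is\ a\ cut}}]=0$. The empty set is a cut exactly when the labelling is legal. Putting $\chi=\sum_{X\ {\rm cut}}(-1)^{|X|}$, we get
\begin{equation}\label{chi}
|S(Q)|=2^m|{\mathbb E}[\sigma\chi]|\le4^m\Pr(\chi\ne0).
\end{equation}

\step{Step 2: a special cut.} We claim that if $\chi\ne0$, then some cut $X$ has the following property.
\begin{quote}
$(*)$\ Every edge $e$ lies in an obstruction whose vertices belong to the block $B$ of the upper end of $e$ and to one child block of $B$.
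\end{quote}
Order the edges so that each comes after all edges below it. Given a cut, scan its edges in this order, deleting an edge whenever the result is still a cut. Some output $X$ has a nonzero signed sum of inputs. A set $X\cup X'$, with $X'\cap X=\emptyset$, gives output $X$ if and only if each $s\in X$ lies in an obstruction that meets $X$ only in $s$ and contains no edge of $X'$ later than $s$. This proves $(*)$ for $e\in X$.

An edge $e\notin X$ must lie in an obstruction that meets $X$ in a single edge $s$ earlier than $e$. Otherwise adding or removing $e$ would pair off the inputs with opposite signs. Since $s$ is earlier, $e$ is not below $s$. So $e$ lies in the block containing the upper end of $s$, and $(*)$ follows.

\step{Step 3: records.} A {\em segment} is a downward path whose first edge is low. A {\em fork} is a union of two downward paths with the same low first edge and with two specified, distinct last vertices. A {\em record} consists of a set $X\subseteq E(Q)$ and a partition of $E(Q)$ into segments, forks and single high edges. A record can be encoded by a bounded number of bits per edge, so there are at most $C^m$ records.

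Given an outcome with $\chi\ne0$ and a cut $X$ satisfying $(*)$, we construct a record by exploring $Q$ from $o$. A {\em frontier} edge is an unexplored edge whose upper end is explored. Use the following rule, breaking ties by a fixed order. If some frontier edge is high, explore it as a single part. Otherwise select a frontier edge $e$ whose upper end lies in a block $B$ of maximum depth.

Take the obstruction given by $(*)$ for $e$. At least one vertex $u$ of its violation lies below $e$. If two do, then they have equal labels and distinct lifts, and we explore the fork from $e$ to these two vertices. Otherwise we explore the segment from $e$ to $u$. An obstruction of the second or third kind contains $o$, and then $B$ is the root block. So one of the following holds.
\begin{itemize}
\item $B$ is the root block and $y_u$ is forbidden.
\item The other vertex $v$ of the violation is explored, lies in $B$ or in a child block, and has the same $B$-coordinate as $u$.
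\item The other vertex $v$ has the same $B$-coordinate as $u$, and lies below another frontier edge $e'$.
\end{itemize}
In the last case $e'$ is low and lies on $[u,v]$. Its upper end is in $B$ or in a child block, hence in $B$ by the maximality of the depth. We then also explore the segment from $e'$ to $v$.

\step{Step 4: the probability of a record.} Fix a record, and generate the labelling part by part, following the rule above. When the rule selects a fork, we demand that its two specified vertices have equal labels and distinct lifts. When it selects a segment $I$ starting in $B$ and ending at $u$, we first choose a {\em partner} $I'$. This is one of the following:
\begin{itemize}
\item another segment, starting with a frontier edge from $B$, whose last vertex has a common index with $u$;
\item a {\em target}, that is, a value which is the $B$-coordinate of an explored vertex in $B$ or a child block having a common index with $u$, or, if $B$ is the root block, the forbidden vertex of $V_{c(u)}$.
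\end{itemize}
We then label $I$, and also $I'$ if it is a segment. We demand that the $B$-coordinate of $u$ equals that of the last vertex of $I'$, or equals the target. Let $q_{II'}$ be the conditional probability of this event.

A {\em run} is a complete sequence of partners and random choices, and its {\em mass} is the probability of the random choices. It is {\em successful} if all demands are met and $X$ is a cut at the end. By Step 3, $\Pr(\chi\ne0)$ is at most the total mass of the successful runs of all records.

Consider a fork $I$ with $|I|$ edges, whose first edge has height $r$. Condition on the common part of its two paths, and on which of its other edges are jumps. If one of these is a jump, the two labels agree with probability $1/N$. If none is, then equal labels and distinct lifts give a closed walk in $H$ containing a cycle. Its length $\ell$ is then at least the girth, so the probability is at most $1/N+\delta^\ell\le2N^{-1/60}$. The first edge is low, so $1/N<\delta^{r/2}\le\delta^{|I|/4}$. Thus the demand is met with conditional probability at most $2\delta^{|I|/240}$.

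For a segment $I$, let $k_I$ be its length, $j_I$ the index of its first edge, and $t_I$ the sum of $|I_w|$ over its vertices $w$ other than the first. Put $\beta=1/(4\Delta+8)$ and
$$
c_I=\beta^{-2t_I}\delta^{k_I/4}.
$$
For a target $I'$ put $k_{I'}=t_{I'}=0$ and $c_{I'}=1$. Let $j_{I'}$ be an index of $u$ that makes it a target (any index of $u$ for the forbidden vertex). When a segment $I$ is selected, put
$$
\alpha_I=\sum_{I'}\frac{q_{II'}}{c_Ic_{I'}},
$$
summing over all available partners.

Divide the conditional probabilities at this moment by $c_Ic_{I'}e^{\alpha_I}$, and those at a fork by $2\delta^{|I|/240}$. The modified weights of the continuations that meet the current demand sum to at most one, because $\alpha e^{-\alpha}\le1$. So the modified masses of the successful runs sum to at most one. Each segment contributes its factor $c_I$ exactly once, we have $\sum t_I\le4m$, and each low edge lies in a segment or a fork. The successful runs of the record therefore have total mass at most
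$$
C^m\delta^{(m-h)/240}\max\exp\Big(\sum_I\alpha_I\Big),
$$
with the maximum taken over successful runs. By (\ref{chi}), it remains to show that $\sum_I\alpha_I=O(m)$ in a successful run.

\step{Step 5: summing over partners.} Fix a successful run. Let $Y_{B,j}$ be the set of $B$-coordinates of the vertices of index $j$ in $B$ and its child blocks. If $B$ is the root block and $m_j\ge1$, add the forbidden vertex of the class of $j$, if there is one. Then $|Y_{B,j}|\le2m_j$ and $\sum_{B,j}|Y_{B,j}|\le12m$.

Let $I$ be a selected segment starting in $B$, and let $I'$ be any partner that was available to it. Put $\ell=k_I+k_{I'}$. Let $x\in Y_{B,j_I}$ and $x'\in Y_{B,j_{I'}}$ be the $B$-coordinates of their first vertices, where $x'=I'$ for a target. If $B$ is not the root block, a jump makes equality of lifts impossible, and so $q_{II'}\le\tilde P^\ell(x,x')$. If $B$ is the root block, let $\Pi$ and $W$ be the block matrices with blocks $J/N$ and $W_{ab}$ for $ab\in E(R)$. Then
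$$
q_{II'}\le(\Pi+W/2)^\ell(x,x')=\big(\Pi^\ell+2^{-\ell}W^\ell\big)(x,x').
$$
This matrix is nonnegative, $\|W\|\le\Delta\delta$, and the entries of $\Pi^\ell$ are at most $\Delta^\ell/N$.

Measure the distance between indices in the Cartesian product of the path ${\mathbb Z}$ with $R$. This graph has maximum degree at most $\Delta+2$, so $\sum_{j'}\beta^{{\rm dist}(j,j')}\le2$. Following $I$ and $I'$ to a common index shows that both ${\rm dist}(j_I,j_{I'})$ and $\ell$ are at most $t_I+t_{I'}$. Hence
$$
(c_Ic_{I'})^{-1}\le\beta^{\ell+{\rm dist}(j_I,j_{I'})}\delta^{-\ell/4}.
$$

Now fix $B$, $\ell$, $j=j_I$ and $j'=j_{I'}$, and suppose that some such pair $(I,I')$ exists. Since $X$ is a cut, a vertex of $B$ is determined by one index and its $B$-coordinate. So each pair $(x,x')$ arises from at most $\Delta(\Delta+1)$ pairs $(I,I')$. The sum of $\delta^{-\ell/4}q_{II'}$ over these pairs is therefore at most
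$$
C\Delta^\ell\Big(|Y_{B,j}|+|Y_{B,j'}|+\one_{B\ {\rm root}}\,\delta^{-\ell/4}\frac{m_jm_{j'}}N\Big).
$$
Since $I$ starts with a low edge, $1\le\delta^{-k_I/4}\le\sqrt{N/m_j}$, and the same holds for $I'$ and $j'$ if $I'$ is a segment. Thus $\delta^{-\ell/4}m_jm_{j'}/N$ is at most $\sqrt{m_jm_{j'}}$ for a segment, and at most $m_{j'}$ for a target. Multiply by $\beta^{\ell+{\rm dist}(j,j')}$ and sum over $\ell$, $j$, $j'$ and $B$. This gives $\sum_I\alpha_I=O(m)$. \eop

\noindent{\bf Proof of Theorem \ref{th3}.} Let $n_a=|c^{-1}(a)|\in\{N-1,N\}$. Let $\pi$ range over the class-preserving bijections from $V(T)$ to the non-forbidden vertices of $H$. Since $1+NW=NA_H/D$ on each pair of adjacent classes, it suffices to prove that
$$
Z=\sum_\pi\prod_{uv\in E(T)}\big(1+NW(\pi u,\pi v)\big)>0 .
$$

A {\em piece} is a class-preserving injection $f$ from a subtree of $T$ with at least one edge to the non-forbidden vertices. Its weight is $w(f)=N^{-1}\prod W(fu,fv)$, with the product over the edges of the subtree. A {\em family} $L$ is a set of pieces with disjoint domains and disjoint images. Write $w(L)$ for the product of its weights, and $D_L$ and $Y_L$ for the unions of its domains and images. For $A\subseteq V(T)$, $Y\subseteq V(H)$ and $s\in[0,\infty)^t$, put
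$$
F_A(Y)=\sum_{L:\ D_L\subseteq A,\ Y_L\cap Y=\emptyset}w(L)\prod_{x\in A\setminus D_L}s_{c(x)},\qquad F_A=F_A(\emptyset).
$$
Expand the product in $Z$, and count the extensions of each family to a bijection using $\int_0^\infty s^kNe^{-Ns}ds=k!/N^k$. We obtain
\begin{equation}\label{int}
N^{-|V(T)|}Z=\int F_{V(T)}\,d\mu,\qquad d\mu=\prod_aNe^{-Ns_a}ds_a .
\end{equation}

By inclusion--exclusion, $F_A(Y)=\sum_L(-1)^{|L|}w(L)F_{A\setminus D_L}(Y_L)$, where $L$ ranges over the families in $A$ all of whose pieces have images meeting $Y$. Fix $x\in A$, separate the piece containing $x$ if there is one, and iterate this identity. The result is
\begin{equation}\label{del}
F_A=s_{c(x)}F_{A\setminus\{x\}}+\sum_{x\in U\subseteq A}k_{x,U}F_{A\setminus U}.
\end{equation}
Here $k_{x,U}$ is the sum of $(-1)^{q-1}\prod_iw(L_i)$ over the finite sequences of nonempty families $L_0,L_1,\ldots$, with $q$ pieces in total, such that the domains partition $U$, the family $L_0$ is a single piece containing $x$, and the image of each piece of $L_{i+1}$ meets $Y_{L_i}$. It depends neither on $A$ nor on $s$. With $\eta=1/16$, we claim that
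\begin{equation}\label{conv}
\sum_{U\ni x}|k_{x,U}|\eta^{-|U|}\le1 .
\end{equation}

Order $V(T)$. In each piece of $L_{i+1}$ take the first vertex whose label lies in $Y_{L_i}$. {\em Attach} it to the unique vertex of $L_i$ with the same label, and {\em mark} the earlier vertices of the piece. At most one piece is attached to any vertex. The domain trees together with the attachments form a {\em pattern}, which determines the family $L_i$ containing each piece.

Identifying each attached pair gives a tree $Q$ rooted at $x$. Put the edges of the pieces of $L_i$ in layer $i$. A vertex $u$ of $Q$ occurs in consecutive layers, and only its first occurrence can be marked. Let $I_u$ be its interval of layers, extended by one to the left if it is marked. Then $Q$ is a layered tree. Its legal labellings correspond exactly to the sequences with this pattern: they say that labels in one layer are distinct and not forbidden, and that marked vertices avoid the labels of the preceding layer.

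If $Q$ has $m$ edges, then either $h\ge m/2$ or $m-h\ge m/2$. By Lemmas \ref{le4} and \ref{le5}, summed over the root label, the pattern contributes at most $N^{1-q}C^m\delta^{m/480}$ to $|k_{x,U}|$. Also $|U|=m+q\le2m$.

To count patterns, explore them from the piece containing $x$. There are at most $2^m$ sequences of piece sizes. A subtree with $k$ edges through a given vertex can be chosen in at most $(4\Delta)^k$ ways, and the set of its vertices receiving attachments in at most $4^k$ ways. Each attached vertex lies in a prescribed class, so there are at most $N$ choices for it. Hence there are at most $(32\Delta)^mN^{q-1}$ patterns with given $m$ and $q\le m$. The left side of (\ref{conv}) is thus at most $\sum_{m\ge1}(C\delta^{1/480})^m\le1$, as $D$ is large.

Fix $s$, and call a class $a$ {\em small} if $s_a<2\eta$. Let $A'$ be the set of vertices of $A$ whose classes are not small. If $A=A'$, then (\ref{del}), (\ref{conv}) and induction on $|A|$ give
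\begin{equation}\label{ratio}
F_A\ge(s_{c(x)}-\eta)F_{A\setminus\{x\}}\ge\eta F_{A\setminus\{x\}}>0\qquad(x\in A).
\end{equation}
Indeed, by induction $F_{A\setminus U}\le\eta^{1-|U|}F_{A\setminus\{x\}}$. For general $A$, a second induction gives
\begin{equation}\label{small}
|F_A|\le(3\eta)^{|A\setminus A'|}F_{A'}.
\end{equation}
For this apply (\ref{del}) to some $x\in A\setminus A'$. By induction and (\ref{ratio}),
$$
|F_{A\setminus U}|\le\eta^{1-|U|}(3\eta)^{|A\setminus A'|-1}F_{A'}\qquad(x\in U\subseteq A),
$$
and (\ref{small}) follows from (\ref{conv}) and $s_{c(x)}<2\eta$.

For $I\subseteq[t]$ let $A_I$ be the set of vertices of $T$ with class outside $I$. Let $G_I>0$ be the $\mu$-integral of $F_{A_I}$ over $s_a\ge2\eta$ $(a\notin I)$; this function does not depend on the other variables. By (\ref{small}), the region in which $I$ is the set of small classes contributes at most $G_I\prod_{a\in I}(3\eta)^{n_a}$ to (\ref{int}) in absolute value. By (\ref{ratio}),
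$$
G_\emptyset\ge G_I\prod_{a\in I}\int_{2\eta}^\infty(s-2\eta)^{n_a}Ne^{-Ns}ds=G_I\prod_{a\in I}e^{-2\eta N}\frac{n_a!}{N^{n_a}}\ge G_I\,e^{-(1+2\eta)N|I|}.
$$
Since $3\eta e^{1+2\eta}<0.6$, the integral in (\ref{int}) is at least $G_\emptyset\big(2-(1+6\cdot0.6^N)^t\big)$. This is positive, because $N\ge t/\eps$. \eop

\subsection{A cycle of expanders}

Let $C_t$ be the cycle on ${\mathbb Z}_t$.

\begin{lemma}\label{le6}
Fix $\Delta$ and an odd $t\ge3$, and let $n$ be large. Let $n_1,\ldots,n_t$ be integers within one of $n/t$ and with sum $n$. Every tree $T$ on $n$ vertices of maximum degree at most $\Delta$ has a homomorphism $c$ to $C_t$ with $|c^{-1}(i)|=n_i$ for all $i$.
\end{lemma}

\Proof Give the root a uniformly random value, and give each child the value of its parent plus or minus one, independently at random. Each value is uniformly distributed. Fix an independent set of at least $n/2$ vertices. Call a vertex of this set {\em $i$-movable} if it has value $i-1$ and all its neighbors have value $i$. This happens with probability at least $2^{-\Delta}/t$.

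As $t$ is odd, the random walk on $C_t$ converges to the uniform distribution. So the covariance of events determined by the closed neighborhoods of two vertices tends to zero with their distance. By Chebyshev's inequality, in some outcome every value is taken $n/t+o(n)$ times, and there are $\Omega(n)$ $i$-movable vertices for every $i$. Any set of movable vertices can be moved simultaneously, each from $i-1$ to $i+1$. The arcs $(i-1,i+1)$ form a single directed cycle, so $o(n)$ moves produce the required counts. \eop

We need two more known results. The first is the sparse regularity lemma of Kohayakawa and R\"odl \cite{Koh}. Given $p>0$, a pair $(W,W')$ of sets of size $w$ has {\em density} $\rho=e(W,W')/(pw^2)$. It is {\em $\eps_1$-regular} if $|e(X,Y)-\rho p|X||Y||\le\eps_1p|X||Y|$ for all $X\subseteq W$ and $Y\subseteq W'$ of size at least $\eps_1w$. The lemma says that for all $\eps_1,K,k_0$ there are $\eta,k_1$ as follows. If $n$ is large and $e(X,Y)\le2Kp|X||Y|$ for all disjoint sets of size at least $\eta n$, then all but $\eps_1n$ vertices can be split into $k\in[k_0,k_1]$ equal clusters, with all but $\eps_1k^2$ pairs $\eps_1$-regular.

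The second is a theorem of K\"uhn, Osthus and Treglown \cite{KOT}. Let $\tau$ be small in terms of $\alpha$, let $\nu\le\tau$, and let $k$ be large. Suppose that a graph on $k$ vertices has minimum degree at least $\alpha k$, and that for every set $S$ with $\tau k<|S|<(1-\tau)k$ at least $|S|+\nu k$ vertices have at least $\nu k$ neighbors in $S$. Then the graph is Hamiltonian.

\begin{lemma}\label{le7}
For all $\gamma,K,\eps_0$ there is $t_0$ such that the following holds for all small enough $\eps$. If $G$ and $P$ are as in Theorem \ref{th2}, then for some odd $t\in[3,t_0]$ there is a partition $V(G)=\bigcup_{i\in{\mathbb Z}_t}V_i$, into classes of size $N-1$ or $N$ with $N=\lceil n/t\rceil$, such that each pair $(V_i,V_{i+1})$ has a matrix as in Theorem \ref{th3}, with $\eps_0$ in place of $\eps$.
\end{lemma}

\Proof Choose an integer $L\ge3$ with $16K^3(1-\gamma)^{2(L-3)}\le1$. The constants in $O(\cdot)$ depend only on $K$, $\gamma$ and $L$. Choose $\theta,\tau,\beta,\eps_1$ in this order, each small in terms of $\eps_0,K,\gamma,L$ and its predecessors. The regularity lemma, with $k_0=1/\eps_1$, then gives $k_1$. Next choose $\sigma$ small in terms of all these, and $\zeta$ small in terms of $\sigma$ as well. Finally, $o(1)$ denotes a quantity that tends to zero with $\eps$, all the other constants being fixed.

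\step{Step 1: an almost regular graph.} By (\ref{sparse}), the entries of $P$ are at most $1/D$, where now $D=1/((K+1)\eps)$. Let $\Gamma\subseteq G$ be given by Lemma \ref{le1}, and put $Q=A_\Gamma/D$ and $p=D/n$. From now on all edges are edges of $\Gamma$. All degrees are $(1+o(1))D$, we have $\|Q-J/n\|\le1-\gamma+o(1)$, and $Q$ satisfies (\ref{sparse}) with $o(1)$ in place of $\eps$.

Let $f$ be a bounded nonnegative function on the vertices, with mean $\bar f$. Integrating (\ref{sparse}) over the level sets of $f$ gives $\sum_{v\in X}Qf(v)\le K|X|\bar f+o(\sqrt{|X|n})$ for all $X$. Consequently
\begin{equation}\label{upper}
Qf(v)\le K\bar f+o(1)
\end{equation}
for all but $o(n)$ vertices $v$.

\step{Step 2: an odd cycle of regular pairs.} Apply the regularity lemma. Discard the clusters that lie in more than a $\sqrt{\eps_1}$-fraction of irregular pairs, and possibly one more. We are left with an odd number $k$ of clusters $W_1,\ldots,W_k$, of size $w=(1-O(\sqrt{\eps_1}))n/k$. Each lies in $O(\sqrt{\eps_1}k)$ irregular pairs. Join two clusters in a graph $\cal R$ if they form a regular pair of density at least $\beta$.

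For $S\subseteq[k]$ let $X=\bigcup_{a\in S}W_a$ and $g_b=Q(X,W_b)/w$. In this sum each cluster contributes at most $2K/k$. The clusters not adjacent to $b$ in $\cal R$ contribute at most $\beta+O(\sqrt{\eps_1})$ in total. For $S=[k]$, (\ref{sparse}) gives $g_b\ge1-O(\sqrt{\eps_1})$, so $\cal R$ has minimum degree at least $k/(4K)$.

Now let $\tau k<|S|<(1-\tau)k$. Again by (\ref{sparse}), $\sum_bg_b\ge|S|-O(\sqrt{\eps_1}k)$. The spectral gap gives
$$
\sum_bg_b^2\le\frac{\|Q\one_X\|_2^2}w\le\frac{|X|-\gamma|X|(1-|X|/n)+o(n)}w\le|S|-\gamma\tau^2k+o(1).
$$
Since $2g-g^2\le\min\{1,2g\}$, at least $|S|+\gamma\tau^2k/2$ indices $b$ have $g_b\ge\gamma\tau^2/8$. Each of them has at least $\gamma\tau^2k/(32K)$ neighbors in $S$. By \cite{KOT}, $\cal R$ has a Hamilton cycle. Number the clusters along it by $a\in{\mathbb Z}_k$.

Consider a consecutive pair, of density $\rho$. By regularity, at most $2\eps_1w$ vertices on each side have degree outside $(\rho\pm\eps_1)pw$ in the pair. Delete exactly $\lceil4\eps_1w\rceil$ vertices from each $W_a$, including all such vertices, and call the remaining set $U_a$. The sets $U_a$ have a common size $u_0$, and the set $E=V(G)\setminus\bigcup U_a$ has $O(\sqrt{\eps_1}n)$ vertices.

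\step{Step 3: random walks and bad vertices.} Put $f_{a,h}=Q^h\one_{U_a}$ for $0\le h\le L$, and $F_{a,h}=(n/u_0)f_{a,h}$. These functions have total mass $(1+o(1))u_0$ and mean $1+o(1)$, respectively. By (\ref{upper}), $F_{a,1}\le K+o(1)$ outside a set of size $o(n)$, and $F_{a,1}$ is bounded everywhere. The spectral gap then gives
$$
\frac1n\|F_{a,h}-1\|_2^2\le K^2(1-\gamma)^{2(h-1)}+o(1)\qquad(h\ge1).
$$
So for $h\in\{L-2,L-1\}$ the set $S_{a,h}=\{F_{a,h}<1/2\}$ has at most $(1/(4K)+o(1))n$ vertices.

Let $Z_0$ be the set of vertices violating (\ref{upper}) for one of the functions $\one_{W_a\setminus U_a}$, $\one_{S_{a,L-2}}$, $\one_{S_{a,L-1}}$ and $Q^h\one_E$ $(0\le h<L)$. Then $|Z_0|=o(n)$. By (\ref{sparse}) there is $\xi=o(1)$ such that every set of at most $2|Z_0|$ vertices spans a graph of average degree at most $\xi D/2$. Starting from $Z_0$, keep adding vertices with more than $\xi D$ neighbors in the current set. This stops at a set $Z$ with $|Z|\le2|Z_0|$.

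Order the vertices so that those outside $Z$ come first, followed by those of $Z$ in the order of repeated removal of a vertex of minimum degree from $\Gamma[Z]$. Then
\begin{equation}\label{order}
\mbox{every vertex has only $o(D)$ later neighbors in $Z$.}
\end{equation}
For $v\notin Z$ we have $Q^h\one_E(v)=O(\sqrt{\eps_1})$ for $1\le h\le L$. For $h\in\{L-1,L\}$, at most $(1/4+o(1))D$ neighbors of $v$ lie in $S_{a,h-1}$. Hence $F_{a,h}(v)\ge1/3$, and
\begin{equation}\label{mix}
f_{a,h}(v)\ge\frac1{4k}\qquad(v\notin Z,\ h\in\{L-1,L\}).
\end{equation}

\step{Step 4: a random partition.} Let $t=(2L+1)k$, which is odd. Say that $i\in{\mathbb Z}_t$ {\em carries} $(a,h)$, where $0\le h\le L$, if
$$
i=(2L+1)a+j\quad\mbox{with}\quad j\equiv h\pmod2,\quad|j|\le2L-h.
$$
The following properties are immediate from the definition.
\begin{itemize}
\item Each $i$ carries at most one pair $(a,h)$ for each $h$, and exactly one for $h=0$. The latter pairs assign consecutive clusters to consecutive positions.
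\item If $i$ carries $(a,h)$ with $h\ge1$, then both $i-1$ and $i+1$ carry $(a,h-1)$.
\item Each $i$ carries a pair with $h\in\{L-1,L\}$.
\end{itemize}
Put
$$
q_i=\frac{1-2\sigma}{2L+1}-\sum\theta^h,
$$
summing over the $h\ge1$ for which $i$ carries a pair $(a,h)$. This number depends only on $i$ modulo $2L+1$, and the positions carrying $(a,0)$ represent each residue once. Their values $q_i$ therefore sum to $1-2\sigma-\Theta$, where $\Theta=\sum_{h=1}^L(2L-h+1)\theta^h$.

The vertices choose {\em states} independently. A vertex $v\notin Z$ chooses:
\begin{itemize}
\item the state $(i,0)$ with probability $q_i$, if $i$ carries $(a,0)$ and $v\in U_a$;
\item the state $(i,h)$ with probability $\theta^hf_{a,h}(v)$, if $h\ge1$, $i$ carries $(a,h)$ and $f_{a,h}(v)\ge3^h\zeta$;
\item to be {\em spare}, with probability $\sigma$;
\item with the remaining probability $g(v)$, to {\em float} at a uniformly random $i\in{\mathbb Z}_t$.
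\end{itemize}
A vertex of $Z$ always floats at a uniformly random position, so $g=1$ on $Z$.

For $v\notin Z$ we have $\sum_af_{a,h}(v)=1-Q^h\one_E(v)+o(1)$. So the states with $h\ge1$ have total probability between $\Theta-O(\sqrt{\eps_1})$ and $\Theta+o(1)$. Thus $g\ge0$, and $g=O(\sqrt{\eps_1})$ outside $E\cup Z$. It follows that
\begin{equation}\label{float}
Qg(v)=O(\sqrt{\eps_1})\qquad(v\notin Z).
\end{equation}
By the choice of $q_i$, the expected number of non-spare vertices at position $i$ is
$$
\frac{(1-2\sigma)u_0}{2L+1}+\frac1t\sum_vg(v)+O(\zeta n),
$$
and the main term does not depend on $i$.

In Step 5 we use, for each vertex, a bounded number of sums over its neighbors, with terms that lie in $[0,1/\zeta]$ and depend on the state of one neighbor. Each sum deviates from its mean by more than $D^{2/3}$ with probability at most $e^{-D^{0.3}}$, and depends on at most $D^3$ of the others. By the Local Lemma, none does so with probability at least $\exp(-ne^{-D^{1/4}})$. The number of spare vertices, or the number of vertices at some position, deviates from its mean by more than $D^{-1/10}n$ with probability at most $\exp(-D^{-1/5}n)$. This is smaller, so we can fix an outcome in which none of these deviations occurs.

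There are $(\sigma+o(1))n$ spare vertices, and $\zeta$ is small compared with $\sigma/t$. So each position has at most $N-1$ non-spare vertices. Distribute the spare vertices arbitrarily so as to obtain classes $V_i$ of size $N-1$ or $N$.

\step{Step 5: the matrices.} Call the vertices in states $(i,0)$ {\em central}, and let $V_i^0$ be the set of central vertices of $V_i$. Then $|V_i^0|=(1-O(\theta))N$. Fix $i$ and $i'=i\pm1$. We give each non-central $v\in V_i$ a set of neighbors in $V_{i'}$, its {\em supports}. Let $M_{ii'}$ be the $V_i\times V_{i'}$ matrix whose row $v$ is the uniform distribution on the supports of $v$, and whose central rows are zero. We claim that its column sums are $O(\theta)$.

Suppose first that $v$ is in state $(i,h)$ with $h\ge1$, and that $i$ carries $(a,h)$. Its supports are its neighbors in state $(i',h-1)$. We have $Qf_{a,h-1}(v)=f_{a,h}(v)\ge3^h\zeta$. The neighbors in $Z$, and those $x$ with $f_{a,h-1}(x)<3^{h-1}\zeta$, account for less than half of this sum. Also $q_{i'}\ge1/(4L)$. So $v$ has at least $\theta^{h-1}Df_{a,h}(v)/(16L)$ supports.

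For any vertex $x$, the sum of $1/f_{a,h}(v)$ over its neighbors $v$ in state $(i,h)$ has mean at most $(1+o(1))\theta^hD$, and is therefore at most $2\theta^hD$. These rows thus contribute at most $32L\theta$ to a column sum.

Now suppose that $v$ is floating or spare. Its supports are its neighbors outside $Z$ in state $(i',L-1)$ or $(i',L)$ and, if $v\in Z$, also its earlier neighbors in $Z$ that float at $i'$. By (\ref{order}), all but $o(D)$ neighbors of $v$ are eligible. By (\ref{mix}), each of them is a support with probability at least $\theta^L/(4k)$. So $v$ has at least $\theta^LD/(8k)$ supports.

A vertex $x\notin Z$ has $O(\sqrt{\eps_1}D/t)$ neighbors floating at $i$, by (\ref{float}), and it has at most $2\sigma D$ spare neighbors. A vertex $x\in Z$ supports only later vertices, and so only $o(D)$ vertices. In both cases these rows contribute at most $\theta$ to the column sum. This proves the claim, and Schur's test gives $\|M_{ii'}\|=O(\sqrt\theta)$.

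Finally, $V_i^0\subseteq U_a$ and $V_{i+1}^0\subseteq U_b$ for two consecutive clusters. Let $\rho\in[\beta,2K]$ be the density of $(W_a,W_b)$, and let $M$ be the biadjacency matrix of $\Gamma[V_i^0,V_{i+1}^0]$ divided by $\rho pN$. A vertex of $V_i^0$ has $(1+O(\eps_1/\beta))\rho pw$ neighbors in $U_b\setminus Z$, by Step 2, (\ref{upper}) and (\ref{order}). Since $q_{i+1}w=(1+O(\theta))N$, the row sums of $M$ are $1+O(\theta)$, and so are the column sums.

For $X\subseteq V_i^0$ and $Y\subseteq V_{i+1}^0$ we have
$$
\big|M(X,Y)-|X||Y|/N\big|=O(\sqrt{\eps_1}/\beta)\sqrt{|X||Y|}.
$$
If $|X|,|Y|\ge\eps_1w$, this is regularity. Otherwise $\sqrt{|X||Y|}\le\sqrt{\eps_1}\,w$, and both terms on the left obey the bound, the first by (\ref{sparse}). By Lemma \ref{le2}, $\|M-J/N\|\le\theta$ on $V_i^0\times V_{i+1}^0$.

Extend $M$ by zeros to $V_i\times V_{i+1}$. It is then within $O(\sqrt\theta)$ of $J/N$ in norm, as only an $O(\theta)$-fraction of the rows and columns are new. The matrix
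$$
M+M_{i,i+1}+M_{i+1,i}^T
$$
is nonnegative and supported on the edges of $G$. Its row and column sums are $1+O(\theta)$, and it is within $O(\sqrt\theta)$ of $J/N$ in norm. As $\theta$ is small in terms of $\eps_0$, we are done. \eop

\noindent{\bf Proof of Theorem \ref{th2}.} Let $\eps_0$ be the constant of Theorem \ref{th3}, and take the partition given by Lemma \ref{le7}. Since $t\le t_0$ and $n\ge1/\eps$, we may assume that $N\ge t/\eps_0$ and that Lemma \ref{le6} applies. That lemma maps any given tree $T$ to $C_t$ with the class sizes $|V_i|$. Theorem \ref{th3}, with $R=C_t$, embeds $T$ in $G$. \eop

\noindent{\bf Proof of Theorem \ref{th1}.} We may assume that $\gamma<1/2$ and $\eps\le\gamma/8$. Let $G'$ be the subgraph. The diagonal entries of $A_G-\frac dnJ$ show that $n\ge1/\eps$. Put
$$
r(v)=1-\frac{\gamma\deg_{G'}(v)}{2d}\in[1-\gamma,1].
$$
We first find a nonnegative matrix $M$, supported on $G'$, with entries at most $4/(\gamma d)$ and with row and column sums $r(v)$. By the max-flow min-cut theorem it is enough to check that
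$$
r(X)+r(Y)-r(V(G))\le\frac4{\gamma d}e_{G'}(X,Y)\qquad\mbox{whenever }|X|\le|Y|.
$$
The left side is at most $|X|-(1-\gamma)|\bar Y|$. If this is positive, then $|\bar Y|\le2|X|$ and $|\bar Y|\le n/(2-\gamma)\le(1+\gamma)n/2$. Therefore
$$
e_{G'}(X,Y)\ge(1/2+\gamma)d|X|-e_G(X,\bar Y)\ge(\gamma/2-\sqrt2\eps)d|X|\ge\gamma d|X|/4,
$$
as required.

The matrix $P=\frac\gamma{2d}A_{G'}+\frac12(M+M^T)$ is symmetric and stochastic. Its entries are at most those of $\frac5{\gamma d}A_G$, so it satisfies (\ref{sparse}) with $K=5/\gamma$ and with $5\eps/\gamma$ in place of $\eps$.

Let $f$ be a unit vector orthogonal to the constants, and fix a sign. The sum of $(f(u)\pm f(v))^2$ over the edges of $G$ is at least $(1-2\eps)d$. The graph $G-G'$ has maximum degree at most $(1/2-\gamma+\eps)d$, so its edges contribute at most $(1-2\gamma+2\eps)d$. The edges of $G'$ thus contribute at least $\gamma d$, and
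$$
1\pm\langle f,Pf\rangle=\sum_{uv\in E(G')}P(u,v)(f(u)\pm f(v))^2\ge\gamma^2/2 .
$$
Hence $\|P-J/n\|\le1-\gamma^2/2$, and Theorem \ref{th2} applies to $G'$. \eop

\section{Concluding remarks}

Our results show that, for spanning trees of bounded degree, a small ratio $\lambda/d$ is needed only to exclude dense spots. Beyond that, any fixed gap will do. In particular, the local resilience of strong spectral expanders for this property is $1/2-o(1)$, even at constant degree.

We have not settled the analogous problem for vertex expanders, which goes back to Johannsen, Krivelevich and Samotij \cite{JKS}. Suppose that all sets $X$ with $|X|<n/(2C)$ have at least $C|X|$ outside neighbors, and that any two disjoint sets of size at least $n/(2C)$ are joined by an edge. Is the graph $\Delta$-universal if $C$ is large in terms of $\Delta$? Theorem \ref{th2} does not apply here, because these conditions do not provide a matrix $P$ with the required properties.

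The regularity lemma makes the dependence of $1/\eps$ on the parameters in Theorems \ref{th1} and \ref{th2} of tower type. It is natural to ask whether a polynomial dependence suffices in Theorem \ref{th1}.

Finally, the proof of Theorem \ref{th3} shows that a certain count is positive, and does not produce an embedding. We do not know how to find one in polynomial time.

\begin{thebibliography}{99}
\bibitem{ABET} P. Allen, J. B\"ottcher, J. Ehrenm\"uller and A. Taraz, The bandwidth theorem in sparse graphs, {\em Adv. Comb.} (2020), Paper 6.
\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov, Embedding nearly-spanning bounded degree trees, {\em Combinatorica} 27 (2007), 629--644.
\bibitem{AS} N. Alon and J. Spencer, {\em The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{BCS} J. Balogh, B. Csaba and W. Samotij, Local resilience of almost spanning trees in random graphs, {\em Random Structures Algorithms} 38 (2011), 121--139.
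\bibitem{BFK} I. Benjamini, M. Fraczyk and G. Kun, Expander spanning subgraphs with large girth, {\em Israel J. Math.} 251 (2022).
\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, {\em Combinatorica} 26 (2006), 495--519.
\bibitem{CZ} Z. Chen and X.-D. Zhang, On the Alon--Krivelevich--Sudakov conjecture for spanning trees, arXiv:2612.32737.
\bibitem{CLZ} A. Cohen Antonir, L. Lichev and M. Zhukovskii, Universality in random graphs via optimal linking systems: trees and beyond, arXiv:2608.06358.
\bibitem{DKL} N. Dragani\'c, J. Kim, H. Lee, D. Munh\'a Correia, M. Pavez-Sign\'e and B. Sudakov, Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions, arXiv:2507.22807.
\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
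\bibitem{Fri} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, {\em Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{HY} J. Han and D. Yang, Spanning trees in sparse expanders, arXiv:2211.04758.
\bibitem{HZ} Han and Zhan, Universality thresholds in random graphs via polynomial transfer, preprint, 2026 (as cited in \cite{CZ}).
\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser and M. Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.
\bibitem{JKS} D. Johannsen, M. Krivelevich and W. Samotij, Expanders are universal for the class of all spanning trees, {\em Combin. Probab. Comput.} 22 (2013), 253--281.
\bibitem{Koh} Y. Kohayakawa, Szemer\'edi's regularity lemma for sparse graphs, in: {\em Foundations of Computational Mathematics}, Springer, 1997, 216--230.
\bibitem{KSS} J. Koml\'os, G. N. S\'ark\"ozy and E. Szemer\'edi, Proof of a packing conjecture of Bollob\'as, {\em Combin. Probab. Comput.} 4 (1995), 241--255.
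\bibitem{Kri} M. Krivelevich, Embedding spanning trees in random graphs, {\em SIAM J. Discrete Math.} 24 (2010), 1495--1500.
\bibitem{KOT} D. K\"uhn, D. Osthus and A. Treglown, Hamiltonian degree sequences in digraphs, {\em J. Combin. Theory Ser. B} 100 (2010), 367--380.
\bibitem{KLS} R. Kyng, K. Luh and Z. Song, Four deviations suffice for rank 1 matrices, {\em Adv. Math.} 375 (2020), 107366.
\bibitem{LR} J. Lei and A. Rinaldo, Consistency of spectral clustering in stochastic block models, {\em Ann. Statist.} 43 (2015), 215--237.
\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, {\em Adv. Math.} 356 (2019), 106793.
\bibitem{SV} B. Sudakov and V. H. Vu, Local resilience of graphs, {\em Random Structures Algorithms} 33 (2008), 409--433.
\end{thebibliography}

\end{document}
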